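\documentclass[12pt, leqno]{amsart}

\usepackage{amssymb, hyperref}
\usepackage{fullpage}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand\bC{{\mathbb C}}
\newcommand\bP{{\mathbb P}}
\newcommand\bQ{{\mathbb Q}}
\newcommand\bZ{{\mathbb Z}}
\newcommand\cE{{\mathcal E}}
\newcommand\cG{{\mathcal G}}
\newcommand\cK{{\mathcal K}}
\newcommand\cL{{\mathcal L}}
\newcommand\cO{{\mathcal O}}
\newcommand\cS{{\mathcal S}}
\newcommand\cX{{\mathcal X}}
\newcommand\hT{\widehat{T}}
\newcommand\hX{\widehat{X}}
\newcommand\hY{\widehat{Y}}
\newcommand\Aut{{\rm Aut}}
\newcommand\Bs{{\rm Bs}}
\newcommand\PGL{{\rm PGL}}
\newcommand\Pic{{\rm Pic}}
\newcommand\Tg{{\rm Tg}}
\newcommand\ch{{\rm ch}}
\newcommand\diag{{\rm diag}}
\newcommand\rk{{\rm rk}}
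\newcommand\td{{\rm td}}

\numberwithin{equation}{section}

\title{Smooth models of projective varieties of small codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
We show that, in characteristic $0$, a smooth non-degenerate subvariety of
$\bP^N$ of dimension $n > 2N/3$, other than a quadric, has at most one
smooth non-degenerate model over a discrete valuation ring. Thus these
varieties have separated moduli. In particular, Hartshorne's conjecture on
complete intersections holds for all varieties with a non-zero vector field.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:int}

Smooth projective varieties of small codimension are expected to be very
special. Hartshorne conjectured in \cite{Hartshorne} that a smooth
subvariety $X \subset \bP^N_{\bC}$ of dimension $n > 2N/3$ is a complete
intersection. This is open, but several of its consequences are theorems.
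Such a variety has the cohomology of a complete intersection in low degrees,
by work of Barth and Larsen (see \cite{Barth, Larsen}), and it is linearly
normal by work of Zak (see \cite{Zak}). The conjecture itself is known for
varieties defined by few equations (see \cite{Faltings}), for those defined
by quadrics (see \cite{IR13}), and for homogeneous varieties (see
\cite[Chap.~III]{Zak}). Recent work deals with dual defective varieties
(see \cite{Fedorov}) and with varieties of small degree (see \cite{Degree}).

Another consequence of the conjecture concerns moduli. Benoist proved that
the moduli stacks of smooth complete intersections are separated, except
for quadrics (see \cite[Thm.~1.7]{Benoist}). In other words, a projective
equivalence between the generic fibers of two smooth families over a
discrete valuation ring extends to the families. This generalizes a result
of Mumford on hypersurfaces (see \cite[Cor.~2.5, Prop.~4.2]{MFK}). It
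implies that the groups of projective automorphisms are finite, which goes
back to \cite{MaMo} for hypersurfaces, and it is a basic tool in the study
of good reduction (see \cite{JL}). For varieties that are not ruled,
separatedness follows from a theorem of Matsusaka and Mumford (see
\cite{MaMu}). For Fano varieties it may fail, and Benoist asks when it holds
(see \cite[Question 1.5]{Benoist}). His proof uses the equations of $X$, so
it does not apply to a variety that is only known to have small codimension.

In this paper, we prove separatedness in the whole range $n > 2N/3$ of
Hartshorne's conjecture, with no assumption on the equations. The result
holds for all smooth non-degenerate varieties other than quadrics, over any
discrete valuation ring of characteristic $0$; the residue characteristic is
arbitrary (Theorem \ref{thm:main}). It follows that the closure of the
characteristic $0$ locus in the corresponding moduli stack is separated over
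$\bZ$ (Theorem \ref{thm:moduli}).

Applied to a constant family, this settles Hartshorne's conjecture for
varieties with an infinite automorphism group: a smooth subvariety of
$\bP^N_{\bC}$ of dimension $n > 2N/3$ that carries a non-zero vector field is
a linear space or a quadric (Theorem \ref{thm:aut}). The group may be
unipotent and of dimension $1$. In all these statements, the bound on $n$ is
optimal (Example \ref{ex:sharp}).

Our approach is based on the family of lines through a general point. Two
distinct smooth models of $X$ yield two norms on the ambient vector space.
The logarithm of their ratio is a function $\varphi$ on $X$, which we
normalize to have extreme values $0$ and $1$. If $y \in X$ lies in the tangent
space at $x$ and $\vert \varphi(x) - \varphi(y) \vert > 1/2$, then the line
$xy$ lies in $X$, and the normal bundle of $X$ splits along it as if $X$ were
defined by quadrics (Proposition \ref{prop:half}). We call such lines tame.
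If some line through a general point is not tame, or if there is no such line
at all, we construct a large subvariety on which $\varphi \geq 1/2$. This
yields a complete family of tame lines through a general point, which is so
large that all lines through that point must be tame after all (Proposition
\ref{prop:tame}). We then adapt the method of Ionescu and Russo, who applied
Faltings' criterion to the variety of lines in \cite{IR13}.

The facts that we need on tangencies and lines are collected in
\S\S \ref{subsec:zak} and \ref{subsec:lines}. In \S \ref{subsec:residual}, we
construct the correspondence from which the above subvariety is obtained;
complete families of tame lines are studied in \S \ref{subsec:complete}.
Section \ref{sec:pairs} contains the estimates on $\varphi$, including the
limit case of the value $1/2$ in \S \ref{subsec:cones}. The main results are
proved in Section \ref{sec:unique}. They rely on a property of Chern classes,
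whose proof is postponed to Section \ref{sec:num}.

Some natural questions remain open: to classify the varieties with two smooth
models when $n = 2N/3$, and to treat discrete valuation rings of positive
characteristic, where lines through a general point need not be free.

\medskip

\noindent
{\bf Notation and conventions.}
A \emph{variety} is an integral separated scheme of finite type over an
algebraically closed field; \emph{points} are closed points and
\emph{subvarieties} are closed. We denote by $V$ a vector space of dimension
$N+1$, by $\bP^N = \bP(V)$ its space of lines, and by $h$ the hyperplane class
of any projective space. A subvariety is \emph{non-degenerate} if it lies in no
hyperplane.

Throughout, $X \subset \bP^N$ is a smooth non-degenerate variety of dimension
$n$ and codimension $c \geq 1$. Thus, $n > 2N/3$ if and only if $n \geq 2c+1$.
We denote by $\hX \subset V$ the affine cone, by $\hT_x \subset V$ its tangent
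space along $x \in X$, and we set $T_x X := \bP(\hT_x)$. We have an exact
sequence of vector bundles
\[ 0 \longrightarrow \hT \longrightarrow V \otimes \cO_X
\longrightarrow Q \longrightarrow 0, \]
where $Q(1)$ is the normal bundle of $X$. A linear form is \emph{tangent at}
$x$ if it vanishes on $\hT_x$, that is, if it lies in $Q_x^*$.

\section{Lines on varieties of small codimension}
\label{sec:lines}

\subsection{The theorems of Zak and Barth}
\label{subsec:zak}

By Zak's theorem on tangencies, which holds in any characteristic, the points
of $X$ at which a given non-zero linear form is tangent form a set of dimension
at most $c-1$ (see \cite[Chap.~I, \S 1]{Zak}).

For a non-zero subspace $U \subset V^*$, let $\Bs(U) \subset X$ be its base
locus, and let $\Tg(U) \subset X$ be the closed set of points at which some
non-zero element of $U$ is tangent. The following consequences of Zak's theorem
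are well-known.

\begin{lemma}\label{lem:zak}
Let $m := \dim(U)$.

\begin{enumerate}

\item[{\rm (i)}] $\dim \Tg(U) \leq c + m - 2$.

\item[{\rm (ii)}] If $\Bs(U)$ has dimension $n-j$, where $2j \leq n-c$, then
$m = j$.

\end{enumerate}

\end{lemma}

\begin{proof}
(i) follows from Zak's theorem, since $\dim \bP(U) = m-1$.

(ii) Clearly $j \leq m$. If $j < m$, choose $U' \subset U$ of dimension $j+1$,
and a subvariety $B \subset \Bs(U)$ of dimension $n-j$. At a smooth point $x$
of $B$, the elements of $U'$ vanish on a subspace of codimension $j$ of $\hT_x$.
Thus $B \subset \Tg(U')$, and (i) yields $n - j \leq c + j - 1$, a contradiction.
\end{proof}

\emph{In the rest of this section, we assume that the characteristic is $0$
and $n \geq 2c+1$.}

Let $Z \subset \bP^M$ be a smooth variety. We say that a cycle class of
codimension $j$ on $Z$ is \emph{scalar} if it is numerically equivalent to a
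rational multiple of $h^j$. A non-zero effective cycle with scalar class meets
every subvariety of $Z$ of dimension at least $j$. By Barth's theorem (see
\cite{Barth}) and the Lefschetz principle,
\begin{equation}\label{eqn:barth}
\text{every class of codimension $j$ on $Z$ is scalar if }
2j \leq 2 \dim(Z) - M.
\end{equation}
For $Z = X$, this condition reads $2j \leq n-c$. Since $n - c \geq 2$, the
group $\Pic(X)$ is generated by $\cO_X(1)$ (see \cite{Larsen} or
\cite[\S 3.2]{Lazarsfeld}). We define integers $e$ and $b$ by
\[ \det(Q) \simeq \cO_X(e), \quad b := c - e. \]
Then $\omega_X \simeq \cO_X(e-n-1)$. Also, $e \geq 1$ since $\hT_x$ is not
constant.

\subsection{Families of lines}
\label{subsec:lines}

Let $\ell \subset X$ be a line. As $Q$ is globally generated, we have
\[ Q \vert_{\ell} \simeq \cO(\beta_1) \oplus \cdots \oplus \cO(\beta_c),
\quad \beta_i \geq 0, \quad \beta_1 + \cdots + \beta_c = e. \]
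We say that $\ell$ is \emph{tame} if all $\beta_i \leq 1$; this makes sense for
any $n$ and $c$, and is an open condition on $\ell$. Recall that $\ell$ is
\emph{free} if $T_X \vert_{\ell}$ is globally generated. We denote by
$A_{\ell} \subset V^*$ the space of forms that are tangent at all points of
$\ell$.

\begin{lemma}\label{lem:tame}
Let $x,y$ be distinct points of a line $\ell \subset X$.

\begin{enumerate}

\item[{\rm (i)}] $\dim(A_{\ell}) \geq b$, with equality if and only if $\ell$
is tame. In particular, $b \geq 0$ if $X$ contains a tame line.

\item[{\rm (ii)}] Each of the natural maps $V^* \to H^0(\ell,\hT^*)$ and
$Q_x^* \to H^0(\ell, \hT^*(-x))$ is surjective if and only if $\ell$ is tame.

\item[{\rm (iii)}] If $\ell$ is free, then the natural map $\hT_y \to Q_x$ has
rank at most $e$, with equality if and only if $\ell$ is tame.

\end{enumerate}

\end{lemma}

\begin{proof}
(i) We have $A_{\ell} = H^0(\ell,Q^*)$. Its dimension is the number of zero
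$\beta_i$, that is, $c - e + \sum_i \max(\beta_i - 1, 0)$.

(ii) Both maps have kernel $A_{\ell}$. Since $\hT^*$ is globally generated of
degree $e$ on $\ell$, their targets have dimensions $n+1+e$ and $e$. Now use (i).

(iii) The bundle $\hT(1)$ is an extension of $T_X$ by $\cO_X$, and hence is nef
on $\ell$. So all summands of $\hT^* \vert_{\ell}$ have degree $0$ or $1$. A form
that is tangent at $x$ and $y$ yields a section of $\hT^* \vert_{\ell}$ with two
zeros, and hence lies in $A_{\ell}$. Thus, $\hT_y \to Q_x$ has rank
$c - \dim(A_{\ell})$.
\end{proof}

We fix a dense open subset $X^0 \subset X$ such that all lines of $X$ meeting
$X^0$ are free (see \cite[II.3.10, II.3.11]{Kollar}). The scheme of pairs
$(x,\ell)$, where $x \in \ell \cap X^0$, is then smooth over $X^0$ (see
[loc.~cit., II.3.5.4]). Its fiber at $x$ is a closed subscheme
\[ Z_x \subset \bP(\hT_x/x) \simeq \bP^{n-1}, \]
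which is either empty for all $x \in X^0$, or smooth of pure dimension
$p := n-1-e$ for all $x \in X^0$. If $b \geq 0$, then
\begin{equation}\label{eqn:p}
p \geq c \quad \text{and} \quad 2p - (n-1) \geq 2b.
\end{equation}
In that case any two components of $Z_x$ meet, so $Z_x$ is empty or irreducible.

\subsection{The residual correspondence}
\label{subsec:residual}

Consider
\[ \Gamma := \{ (x,y) \in X \times X ~\vert~ y \in T_x X \}. \]
This is the zero locus of a section of $Q \boxtimes \cO_X(1)$, so its
components have codimension at most $c$. It contains the diagonal $\Delta$.
We say that $(x,y)$ is a \emph{tame pair} if $x \neq y$ and the line $xy$ is a
tame line of $X$.

\begin{proposition}\label{prop:residual}
At least one of the following holds:

\begin{enumerate}

\item[{\rm (a)}] For some $x \in X^0$, the scheme $Z_x$ is non-empty and
consists of tame lines.

\item[{\rm (b)}] There exists a subvariety $S \subset \Gamma$ containing
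$\Delta$, of dimension at least $2n-c$, whose general point is not a tame pair.

\end{enumerate}

\end{proposition}

\begin{proof}
If $X$ is not covered by lines, we take for $S$ a component of $\Gamma$
containing $\Delta$. So we may assume that $X$ is covered by lines and that (a)
fails. Then some irreducible closed family of non-tame lines covers $X$. The pairs
of points on these lines form a subvariety $S' \subset \Gamma$ containing $\Delta$.

Let $\Omega := (X^0 \times X) \setminus \Delta$, and let
$\Sigma \subset \Gamma \cap \Omega$ be the set of pairs that are not tame. We
claim that $\Sigma$ is closed in $\Omega$, and that all its components have
codimension at most $c$. Granting this, we take for $S$ the closure of a
component of $\Sigma$ containing $S' \cap \Omega$.

The claim is local. Let $\Lambda \subset \Omega$ be the closed set of pairs
that span a line of $X$. Away from $\Lambda$, we have $\Sigma = \Gamma$ and the
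claim is clear. By \S \ref{subsec:lines}, $\Lambda$ is smooth over $X^0$, of
codimension $e$ in $\Omega$. So near any of its points, its ideal is generated by
functions $u = (u_1,\ldots,u_e)$ whose differentials with respect to $y$ are
independent. Let $f = (f_1,\ldots,f_c)$ be the local components of the section
defining $\Gamma$. Then $f = M u$ for some $c \times e$ matrix $M$ of regular
functions. At a point $(x,y) \in \Lambda$, we have $d_y f = M \, d_y u$, and hence
$M$ has the same rank as $\hT_y \to Q_x$. In view of Lemma \ref{lem:tame} (iii),
$\Sigma$ is locally the preimage under $(M,u)$ of
\[ W := \{ (M,u) ~\vert~ M u = 0, \; \rk(M) < e \}, \]
a closed subset of an affine space of dimension $ce + e$.

The triples $(M,u,\theta)$, where $\theta \in \bP^{e-1}$, $M \theta = 0$ and
$u \in \theta$, form a vector bundle over $\bP^{e-1}$ of total dimension
$ce + e - c$. It maps onto $W$, injectively where $u \neq 0$. So $W$ is
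irreducible of codimension $c$ in a smooth variety, which implies the claim.
\end{proof}

The variety $W$ is the generic residual intersection of a complete
intersection, see \cite{HU}.

\begin{lemma}\label{lem:meets}
Let $S$ be as in Proposition \ref{prop:residual} (b). Let $L,L' \subset \bP^N$
be linear subspaces of codimensions $a,a' \leq n$, where $a + a' \leq 2n-c$.
Then $S$ meets $L \times L'$.
\end{lemma}

\begin{proof}
Let $q := \dim(S)$, and let $h_1,h_2$ be the hyperplane classes of the two
factors. Consider the numbers $h_1^i h_2^{q-i} \cdot S$, where
$q-n \leq i \leq n$. The first and the last are positive, since both projections
$S \to X$ are surjective. By the Khovanskii--Teissier inequalities for nef classes
(see \cite[\S 1.6.A]{Lazarsfeld}), each of the others is at least a weighted
geometric mean of these two, and hence is positive too. Taking
$i = \max(a,q-n)$, we see that $h_1^a h_2^{a'} \cdot S \neq 0$.
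\end{proof}

\subsection{Complete families of tame lines}
\label{subsec:complete}

In this subsection, we assume that $X$ is covered by lines and that $b \geq 0$.
We will show in Proposition \ref{prop:chern} that the classes $c_i(Q)$ are then
scalar for all $i \leq b+2$.

Let $Z$ be a smooth projective variety with a morphism to the scheme of lines of
$X$. Denote by $\cS$ the tautological bundle of rank $2$ on $Z$, and by
$\pi : \bP(\cS) \to Z$, $\mu : \bP(\cS) \to X$ the natural maps. Then
$\cE := \pi_* \mu^*(\hT^*)$ is a vector bundle of rank $n+1+e$, and
$R^1 \pi_* \mu^*(\hT^*) = 0$.

\begin{lemma}\label{lem:grr}
For $i \leq b+1$, the class $c_i(\cE)$ is numerically equivalent to a polynomial
in the Chern classes of $\cS$ with rational coefficients.
\end{lemma}

\begin{proof}
By the Grothendieck--Riemann--Roch theorem,
$\ch(\cE) = \pi_*(\mu^* \ch(\hT^*) \cdot \td(T_{\pi}))$. The terms of degree at
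most $b+1$ only involve the $\ch_j(\hT^*)$ for $j \leq b+2$, which are scalar.
Moreover, $c_1(T_{\pi}) = 2 \mu^* h + \pi^* c_1(\cS)$, and the classes
$\pi_*(\mu^* h^j)$ are polynomials in the Chern classes of $\cS$.
\end{proof}

Now let $Z = Z_x$, where $x \in X^0$. Then $\cS \simeq \cO \oplus \cO(-1)$. The
kernel $E$ of the evaluation map $\cE \to \hT_x^* \otimes \cO$ is a vector bundle
of rank $e$, and $c_i(E)$ is scalar for $i \leq b+1$ by the above lemma. By Lemma
\ref{lem:tame} (ii), the natural map
\[ \alpha : Q_x^* \otimes \cO_{Z_x} \longrightarrow E \]
is surjective exactly at the tame lines.

\begin{proposition}\label{prop:complete}
Let $x \in X^0$.

\begin{enumerate}

\item[{\rm (i)}] If $Z_x$ has a subvariety of dimension at least $b+1$ that
consists of tame lines, then $Z_x$ consists of tame lines.

\item[{\rm (ii)}] If $Z_x$ consists of tame lines, then
$Q \simeq \cO_X(1)^{\oplus c}$.

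\end{enumerate}

\end{proposition}

\begin{proof}
(i) Assume that the degeneracy locus $D$ of $\alpha$ is non-empty. Its components
have codimension at most $c - e + 1 = b+1$. A component of codimension at most $b$
has a scalar class, by (\ref{eqn:barth}) and (\ref{eqn:p}). If there is no such
component, then $D$ supports a non-zero effective cycle whose class is a polynomial
in $c_1(E),\ldots,c_{b+1}(E)$, by the Thom--Porteous formula (see
\cite[Thm.~14.4]{Fulton}). This class is scalar as well. In either case, $D$ meets
every subvariety of dimension at least $b+1$, a contradiction.

(ii) We first use a Chern class argument in the spirit of \cite{Faltings} and
\cite{IR13}. The kernel $\cK$ of $\alpha$ is a vector bundle of rank $b$, whose
Chern classes are scalar by (\ref{eqn:barth}) and (\ref{eqn:p}). Since
$c(\cK) c(E) = 1$, all Chern classes of $E$ are scalar too. So $c(\cK)$ and $c(E)$
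are given by polynomials in $h$ of degrees at most $b$ and $e$, whose product is
$1$ modulo $h^{p+1}$. As $b + e = c \leq p$, both polynomials equal $1$.

In particular, $c_1(E)$ is numerically trivial. So the morphism from $Z_x$ to a
Grassmannian defined by $\alpha$ is constant, that is, $A_{\ell}$ is independent of
$\ell \in Z_x$. Its elements are tangent along the cone over $Z_x$, which has
dimension $p + 1 > c-1$. By Zak's theorem, it follows that $b = 0$.

Let $\cL$ be the component of the scheme of lines that contains $Z_x$. It covers
$X$ and is smooth along $Z_x$. We now take for $Z$ a desingularization of $\cL$ that
is an isomorphism over the smooth locus. The determinant of
$V^* \otimes \cO_Z \to \cE$ is a section of $\det(\cE)$, which vanishes exactly at
the non-tame lines. By Lemma \ref{lem:grr}, $c_1(\cE)$ is numerically a multiple of
$c_1(\cS)$; restricting to $Z_x$, we see that this multiple is $0$. A non-zero
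section of a numerically trivial line bundle has no zeros. Thus,
$Q \vert_{\ell} \simeq \cO(1)^{\oplus c}$ for all $\ell \in \cL$.

We conclude by a result of Andreatta and Wi\'sniewski (see \cite[Prop.~1.2]{AW}):
on a Fano manifold of Picard number $1$, a vector bundle that restricts to
$\cO(a)^{\oplus r}$ on all members of an unsplit covering family of rational curves
is a direct sum of $r$ copies of a line bundle.
\end{proof}

\section{Pairs of smooth models}
\label{sec:pairs}

\subsection{Models and norms}
\label{subsec:norms}

In this section, we make no assumption on $n$ and $c$. Let $R_0$ be a discrete
valuation ring of characteristic $0$, with uniformizer $t$. We extend its absolute
value to an algebraic closure $K$ of its fraction field, and denote by $R$ the
valuation ring of $K$. It is henselian, with an algebraically closed residue field
$k$. Let $V := K^{N+1}$, and
\[ g = \diag(g_0,\ldots,g_N), \quad g_j = t^{-a_j}, \quad
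0 = a_0 \leq \cdots \leq a_N, \quad \rho := \vert g_N \vert > 1. \]
We consider closed subschemes $\cX_0,\cX_1 \subset \bP^N_{R_0}$, smooth over $R_0$,
whose geometric fibers are non-degenerate varieties. We assume that their fibers
over $K$ are $X$ and $gX$, and we denote their fibers over $k$ by $X_0$ and $X_1$.

For $v \in V$, let $\vert v \vert_0 := \max_j \vert v_j \vert$ and
$\vert v \vert_1 := \vert g v \vert_0$. Then
$\vert v \vert_0 \leq \vert v \vert_1 \leq \rho \vert v \vert_0$, so we obtain a
function
\[ \varphi : \bP^N(K) \longrightarrow [0,1], \quad
v \longmapsto \log_{\rho}(\vert v \vert_1/\vert v \vert_0). \]
It is locally constant for the topology defined by the absolute value. Recall that
a non-empty Zariski open subset of a $K$-variety is dense for this topology.

Let $r_0 : \bP^N(K) \to \bP^N(k)$ be the reduction map, and $r_1 := r_0 \circ g$.
Then $r_i$ sends $X$ onto $X_i$. Let
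\[ I_0 := \{ j ~\vert~ g_j = 1 \}, \quad I_1 := \{ j ~\vert~ g_j = g_N \}, \quad
m_i := \# I_i. \]
Denote by $U_i$ the space of linear forms on $k^{N+1}$ spanned by the coordinates
with index in $I_i$. We always take the loci $\Bs(U_0)$, $\Tg(U_0)$ in $X_1$, and
$\Bs(U_1)$ in $X_0$. For $x \in X$, the definitions yield
\begin{equation}\label{eqn:extreme}
\varphi(x) = 0 \Leftrightarrow r_1(x) \notin \Bs(U_0), \qquad
\varphi(x) = 1 \Leftrightarrow r_0(x) \notin \Bs(U_1).
\end{equation}
Both values are attained, since $X_0$ and $X_1$ are non-degenerate. Also, let
$F \subset k^{N+1}$ be the span of the basis vectors with index in $I_0$. If
$\vert v \vert_1 \leq 1$, then $v \in R^{N+1}$ and its reduction lies in $F$. In
particular, $r_0(x) \in \bP(F)$ if $\varphi(x) = 0$.

The situation is symmetric: replacing $X$ with $gX$ and $g$ with $g_N g^{-1}$, and
reversing the order of the coordinates, we exchange the indices $0,1$ and replace
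$\varphi$ with $1 - \varphi$.

Choose a finite set $\cG_0$ of forms of some degree $d$ that generates the ideal
sheaf of $\cX_0$. Let $\cG_1$ be the pull-back under $g$ of such a set for $\cX_1$,
with the same $d$. For $v \in V$, let
\[ \delta_i(v) := \inf_{w \in \hX} \vert v - w \vert_i. \]
For a non-zero $w \in \hX$, we still denote by $\vert \cdot \vert_i$ the quotient
norm on $Q_w = V/\hT_w$, and by $[u]$ the class of $u \in V$. Clearly,
\begin{equation}\label{eqn:compare}
\delta_0(v) \leq \delta_1(v) \leq \rho \, \delta_0(v), \qquad
\vert [u] \vert_0 \leq \vert [u] \vert_1 \leq \rho \, \vert [u] \vert_0.
\end{equation}

\begin{lemma}\label{lem:distance}
Let $u \in V$, and let $v \in V$, $w \in \hX$ be non-zero. The infima defining
$\delta_i(v)$ and the norm of $[u] \in Q_w$ are attained. Moreover:

\begin{enumerate}

\item[{\rm (i)}] $\delta_i(v) = \vert v \vert_i^{1-d} \max_{G \in \cG_i} \vert G(v) \vert$.

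\item[{\rm (ii)}] $\vert [u] \vert_i = \vert w \vert_i^{1-d} \max_{G \in \cG_i} \vert dG_w(u) \vert$.

\item[{\rm (iii)}] If $\vert u \vert_i \leq \vert w \vert_i$, then
$\delta_i(w+u) \leq \max( \vert [u] \vert_i, \, \vert u \vert_i^2/\vert w \vert_i )$.

\end{enumerate}

\end{lemma}

\begin{proof}
We may assume that $i = 0$ and $\vert v \vert_0 = \vert w \vert_0 = 1$.

(i) Let $\varepsilon \in R$ generate the ideal spanned by the $G(v)$. If
$w' \in \hX$ and $\vert v - w' \vert_0 < 1$, then
$\vert G(v) \vert = \vert G(v) - G(w') \vert \leq \vert v - w' \vert_0$. So
$\delta_0(v) \geq \vert \varepsilon \vert$. If $\vert \varepsilon \vert = 1$, then
equality is attained at $w' = 0$. Otherwise, $v$ yields a point over
$R/\varepsilon R$ of the punctured cone over $\cX_0$. This cone is smooth, so the
point lifts to $R$ by Hensel's lemma.

(ii) By smoothness, the $dG_w$ generate a direct summand of rank $c$ of the dual of
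$R^{N+1}$, with orthogonal $\hT_w \cap R^{N+1}$. This yields the assertion. It also
shows that $\hT_w \cap R^{N+1}$ reduces onto the affine tangent space of $X_0$ at
$r_0(w)$.

(iii) We may assume that $\vert u \vert_0 < 1$. Then apply (i), (ii) and Taylor's
formula.
\end{proof}

\begin{lemma}\label{lem:strict}
Let $v \in V$ be non-zero. Assume that $r_0(v) \in X_0$ and that the tangent space of
$X_0$ at this point contains $\bP(F)$.

\begin{enumerate}

\item[{\rm (i)}] If $v \in \hX$, then $\vert q \vert_0 < \vert q \vert_1$ for all
non-zero $q \in Q_v$.

\item[{\rm (ii)}] If $v \notin \hX$, then $\delta_0(v) < \delta_1(v)$.

\end{enumerate}

\end{lemma}

\begin{proof}
(i) We may assume that $q = [u]$, where $\vert q \vert_1 = \vert u \vert_1 = 1$. The
reduction of $u$ lies in $F$, and hence is the reduction of a vector of $\hT_v$. Thus,
$\vert q \vert_0 < 1$.

(ii) We may assume that $\vert v \vert_0 = 1$; then $0 < \delta_0(v) < 1$. Suppose that
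$\delta_0(v) = \delta_1(v) =: \delta$. Write $v = w + u$, where $w \in \hX$ and
$\vert u \vert_1 = \delta$. Then $\vert u \vert_0 \leq \delta < 1$, so that
$\vert w \vert_0 = 1$ and $r_0(w) = r_0(v)$. By (i), we have
$\vert [u] \vert_0 < \delta$ in $Q_w$. Lemma \ref{lem:distance} (iii) now yields
$\delta_0(v) < \delta$, a contradiction.
\end{proof}

\subsection{Tangent trisecants}
\label{subsec:trisecants}

We now compare the two distances to $\hX$ along a line that is tangent to $X$ and
meets it again.

\begin{proposition}\label{prop:half}
Let $x \in X$ and $y \in X \cap T_x X$. Assume that $(x,y)$ is not a tame pair.

\begin{enumerate}

\item[{\rm (i)}] $\vert \varphi(x) - \varphi(y) \vert \leq 1/2$.

\item[{\rm (ii)}] If $\varphi(x) = 0$ and $\varphi(y) = 1/2$, then the linear span of
$r_0(y)$ and $\bP(F)$ is not contained in $X_0$.

\end{enumerate}

\end{proposition}

\begin{proof}
By symmetry, we may assume that $\tau := \varphi(y) - \varphi(x) > 0$. We lift $x,y$
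to vectors with $\vert x \vert_0 = \vert y \vert_0 = 1$, and set $v(s) := x + s y$. Let
$\ell$ be the line $xy$. We define functions $f_0,f_1$ on $K$, and polynomials $p_G$
for $G \in \cG_0 \cup \cG_1$, as follows.

If $\ell \not\subset X$, let $f_i(s) := \delta_i(v(s))$ and $p_G(s) := G(v(s))$. Then
$s^2$ divides $p_G$ as $y \in T_x X$, and $\deg(p_G) \leq d-1$ as $y \in X$.

If $\ell \subset X$, then $\ell$ is not tame, so $Q \vert_{\ell}$ has a non-zero section
$\sigma$ that vanishes to order at least $2$ at $x$. Let
$f_i(s) := \vert \sigma(v(s)) \vert_i$ and $p_G(s) := dG_{v(s)}(\sigma(v(s)))$. Since
$dG$ defines a map $Q \to \cO_X(d-1)$, we see again that $p_G$ is a polynomial of degree
at most $d-1$, divisible by $s^2$.

In both cases, (\ref{eqn:compare}) and Lemma \ref{lem:distance} yield
\[ f_0 \leq f_1 \leq \rho f_0, \qquad
f_i(s) = \vert v(s) \vert_i^{1-d} \max_{G \in \cG_i} \vert p_G(s) \vert, \]
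and $f_i$ is not identically zero. For $\lambda \in \vert K^* \vert$, let $M_i(\lambda)$
be the maximum of the $\vert p_{G,j} \vert \lambda^j$, where $G \in \cG_i$ and
$p_G = \sum_j p_{G,j} s^j$. If $\vert s \vert = \lambda$ and $s$ avoids finitely many
open discs of radius $\lambda$, then
\[ \max_{G \in \cG_i} \vert p_G(s) \vert = M_i(\lambda), \qquad
\vert v(s) \vert_i = \max(\vert x \vert_i, \lambda \vert y \vert_i). \]
Such $s$ exist because $k$ is infinite. Note that
$\vert x \vert_1/\vert y \vert_1 = \rho^{-\tau}$. So for
$\rho^{-\tau} \leq \lambda \leq 1$, the values of $f_0$ and $f_1$ at such $s$ are
\[ \Phi_0(\lambda) := M_0(\lambda), \qquad
\Phi_1(\lambda) := (\lambda \vert y \vert_1)^{1-d} M_1(\lambda). \]
As only the exponents $2 \leq j \leq d-1$ occur, $\Phi_0(\lambda)/\lambda^2$ is
non-decreasing and $\Phi_1(\lambda)$ is non-increasing. Therefore,
\begin{equation}\label{eqn:chain}
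\Phi_0(1) \geq \rho^{2\tau} \Phi_0(\rho^{-\tau})
\geq \rho^{2\tau-1} \Phi_1(\rho^{-\tau})
\geq \rho^{2\tau-1} \Phi_1(1).
\end{equation}
Since $\Phi_1(1) \geq \Phi_0(1) > 0$, this proves (i).

For (ii), assume that the span $\Pi$ of $r_0(y)$ and $\bP(F)$ lies in $X_0$. We have
$r_0(x) \in \bP(F)$, and hence $r_0(v(s)) \in \Pi$ for $s$ as above with
$\vert s \vert = 1$. The tangent space of $X_0$ at this point contains $\Pi$. So
$\Phi_0(1) < \Phi_1(1)$ by Lemma \ref{lem:strict}. This contradicts (\ref{eqn:chain}),
as $\tau = 1/2$.
\end{proof}

\begin{example}\label{ex:veronese}
The value $1/2$ does occur. Let $X \subset \bP^4$ be the projected Veronese surface,
consisting of the binary quartics in $z,w$ that are squares. Let $\cX_0 = \cX_1$ be
the constant family over $\bC[[t]]$, and let $g$ be induced by $w \mapsto t^{-1} w$.
For $x = z^4$ and $y = z^2 w^2$, we have $y \in T_x X$ and the line $xy$ does not lie
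in $X$. Here $\varphi(x) = 0$ and $\varphi(y) = 1/2$.
\end{example}

\subsection{Cones in the special fiber}
\label{subsec:cones}

We now exclude the value $1/2$ when it is the minimum of $\varphi$ on a large
subvariety. Let $C \subset \bP^N_k$ be the closed set of those points whose linear span
with $\bP(F)$ lies in $X_0$.

\begin{lemma}\label{lem:cone}
Let $y \in X$ satisfy $\varphi(y) > 0$ and $r_1(y) \notin \Tg(U_0)$. Then
$r_0(y) \in C$.
\end{lemma}

\begin{proof}
Lift $y$ to a vector with $\vert y \vert_0 = 1$; then $\vert y \vert_1 > 1$. By
assumption, the coordinates with index in $I_0$ are linearly independent on the affine
tangent space of $X_1$ at $r_1(y)$. So for any $f \in F$, there exists $u \in \hT_y$
with $\vert u \vert_1 \leq 1$, whose coordinates with index in $I_0$ reduce to those of
$f$. Then $u$ reduces to $f$. By Lemma \ref{lem:distance} (iii), we have
\[ \delta_0(y+u) \leq \delta_1(y+u) \leq 1/\vert y \vert_1 < 1. \]
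Thus, the reduction of $y + u$ lies in the affine cone over $X_0$.
\end{proof}

We will also need a standard form of the maximum principle; we include a proof for
convenience.

\begin{lemma}\label{lem:max}
Let $Y \subset \bP^N_K$ be a subvariety, $D \subset \bP^N_k$ a closed set with
$\dim(D) < \dim(Y)$, and $P$ a form of degree $a$ on $V$. Then the function
$\vert P(y) \vert/\vert y \vert_1^a$ on $Y$ attains its maximum at some point $y$ such
that $r_1(y) \notin D$.
\end{lemma}

\begin{proof}
Let $q := \dim(Y)$. The special fiber $Y_1$ of the closure of $gY$ in $\bP^N_R$ has
dimension $q$. Choose $q+1$ linear forms without common zero on $Y_1$, lift them to
$R$, and compose them with $g$. This yields a finite surjective map
$\eta : \hY \to K^{q+1}$ such that $\vert \eta(y) \vert = \vert y \vert_1$, for the
maximum norm on $K^{q+1}$.

Let $T^m + b_1 T^{m-1} + \cdots + b_m$ be the minimal polynomial of $P \vert_{\hY}$ over
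the function field of $K^{q+1}$. Each $b_j$ is a form on $K^{q+1}$, and $(\eta,P)$ maps
$\hY$ onto the hypersurface defined by this polynomial. So the maximum of
$\vert P \vert$ on $\eta^{-1}(z)$ is $\max_j \vert b_j(z) \vert^{1/j}$. On the set
$\vert z \vert = 1$, all the $\vert b_j(z) \vert$ are maximal as soon as the reduction
of $z$ lies in a certain dense open subset of $\bP^q_k$. We may choose this reduction
outside the image of $D \cap Y_1$.
\end{proof}

\begin{proposition}\label{prop:large}
Let $Y \subset X$ be a subvariety of dimension at least $c + m_0 - 1$ on which
$\varphi \geq 1/2$. Let $x \in X$ satisfy $\varphi(x) = 0$. Then $(x,y)$ is a tame pair
for all $y \in Y \cap T_x X$.
\end{proposition}

\begin{proof}
If $(x,y)$ is not a tame pair, then $\varphi(y) = 1/2$ and $r_0(y) \notin C$ by
Proposition \ref{prop:half}. Choose a form $P$ over $R$, of degree $a \geq 1$, whose
reduction $\bar{P}$ vanishes on $C$ but not at $r_0(y)$. For all $y' \in Y$, we have
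\[ \frac{\vert P(y') \vert}{\vert y' \vert_1^a} =
\frac{\vert P(y') \vert}{\vert y' \vert_0^a} \, \rho^{- a \varphi(y')}
\leq \rho^{-a/2}, \]
with equality if and only if $\varphi(y') = 1/2$ and $\bar{P}(r_0(y')) \neq 0$. Equality
holds at $y$. Also, $\dim \Tg(U_0) < \dim(Y)$ by Lemma \ref{lem:zak} (i). In view of
Lemma \ref{lem:max}, equality holds at some $y'$ such that $r_1(y') \notin \Tg(U_0)$.
But then $r_0(y') \in C$ by Lemma \ref{lem:cone}, so that $\bar{P}(r_0(y')) = 0$, a
contradiction.
\end{proof}

\section{Uniqueness of smooth models}
\label{sec:unique}

\subsection{Construction of tame lines}
\label{subsec:construction}

We keep the notation and assumptions of \S \ref{subsec:norms}, and assume that
$n \geq 2c+1$. Then the results of Section \ref{sec:lines} apply to the $K$-variety $X$.

\begin{proposition}\label{prop:tame}
For some $x \in X^0$, the scheme $Z_x$ is non-empty and consists of tame lines.
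\end{proposition}

\begin{proof}
By Proposition \ref{prop:residual}, we may assume that there is a subvariety $S$ as in
(b) there. Proposition \ref{prop:half} (i) yields
\begin{equation}\label{eqn:short}
\vert \varphi(x) - \varphi(y) \vert \leq 1/2
\end{equation}
on a dense Zariski open subset of $S$. As $\varphi$ is locally constant,
(\ref{eqn:short}) holds on the whole of $S$.

For $i = 0,1$, let $j_i := n - \dim \Bs(U_i)$, where the empty set has dimension $-1$.
Then $1 \leq j_i \leq n+1$, and we may assume that $j_0 \leq j_1$ by symmetry. A general
linear subspace of $\bP^N_k$ of codimension $n+1-j_i$ does not meet $\Bs(U_i)$. Lifting
its equations and using (\ref{eqn:extreme}), we obtain a linear subspace
$L_i \subset \bP^N_K$ of that codimension, such that $\varphi = i$ on $X \cap L_i$.

By (\ref{eqn:short}), $S$ does not meet $L_1 \times L_0$. So Lemma \ref{lem:meets} yields
\[ j_0 + j_1 \leq c+1. \]
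In particular, $j_1 \leq c$ and $2 j_0 \leq n-c$. Thus, $m_0 = j_0$ by Lemma
\ref{lem:zak} (ii).

Next, consider the image of $S \cap (L_1 \times X)$ under the second projection. We have
$\varphi \geq 1/2$ on this closed set, by (\ref{eqn:short}). It meets every linear subspace
of codimension $n-c-1+j_1$, by Lemma \ref{lem:meets} again. So it has a component $Y$ such
that
\[ \dim(Y) \geq n - c - 1 + j_1 \geq c + j_1 \geq c + m_0 \geq c+1. \]

The set where $\varphi = 0$ is non-empty and open for the topology of the absolute value,
and hence contains a point $x \in X^0$. As $T_x X$ has codimension $c$, it meets $Y$. By
Proposition \ref{prop:large}, every point of $Y \cap T_x X$ lies on a tame line through $x$.
In particular, $X$ is covered by lines and $b \geq 0$.

The cone over $Z_x$ with vertex $x$ is contained in $T_x X$, has codimension $e$ in the
smooth variety $X$, and meets $Y$. So its intersection with $Y$ has dimension at least
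$c + 1 - e = b+1$. As $x \notin Y$, each line through $x$ meets $Y$ in a finite set. Thus,
the lines of $Z_x$ that meet $Y$ form a closed set of dimension at least $b+1$, and they are
all tame. We conclude by Proposition \ref{prop:complete} (i).
\end{proof}

\subsection{The case of a split normal bundle}
\label{subsec:split}

We still consider the setting of \S \ref{subsec:norms}. The next argument is a variant of
that of Benoist for complete intersections contained in a pencil of quadrics (see
\cite[\S\S 2.3, 2.4]{Benoist}), where the linear space $\bP(F)$ plays the same part.

\begin{proposition}\label{prop:split}
If $Q \simeq \cO_X(1)^{\oplus c}$, then $c = 1$ and $X$ is a quadric.
\end{proposition}

\begin{proof}
By symmetry, we may assume that $m_1 \leq m_0$. For $x \in X$, let $\rho^{\psi(x)}$ be the
ratio of the norms induced by $\vert \cdot \vert_1$ and $\vert \cdot \vert_0$ on
$\det(Q_x)$. By (\ref{eqn:compare}), we have $0 \leq \psi(x) \leq c$, and $\psi(x) = c$ if
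and only if $\vert \cdot \vert_1 = \rho \vert \cdot \vert_0$ on $Q_x$.

Choose a nowhere vanishing section of $\det(Q)(-c)$. Each $\cX_i$ is smooth with an
irreducible special fiber, so a scalar multiple of this section trivializes the natural
extension of $\det(Q)(-c)$ to $\cX_i$. Thus, both norms of the section are constant on $X$;
that is, $\psi + c \varphi$ is constant. As $\varphi$ takes the values $0$ and $1$, this
constant is $c$.

Now let $\varphi(x) = 0$. Then $\vert \cdot \vert_1 = \rho \vert \cdot \vert_0$ on $Q_x$.
Denoting by $\epsilon_0,\ldots,\epsilon_N$ the standard basis vectors, we obtain
\begin{equation}\label{eqn:small}
\vert [\epsilon_j] \vert_0 \leq \rho^{-1} \vert g_j \vert < 1 \quad (j \notin I_1).
\end{equation}
So the unit ball of $Q_x$ for $\vert \cdot \vert_0$ is generated by the $[\epsilon_j]$,
$j \in I_1$, and the unit ball for $\vert \cdot \vert_1$ is generated by the
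$[g^{-1}\epsilon_j]$, $j \in I_1$. The latter means that the affine tangent space of $X_1$
at $r_1(x)$ and the $\epsilon_j$, $j \in I_1$, together span $k^{N+1}$. As $U_0$ vanishes
on these $\epsilon_j$, it follows that $r_1(x) \notin \Tg(U_0)$.

Therefore, the linear projection $X_1 \setminus \Bs(U_0) \to \bP(F)$ is smooth, and hence
dominant. It sends $r_1(x)$ to $r_0(x)$. So $\bP(F) \subset X_0$, and the points $r_0(x)$
with $\varphi(x) = 0$ are dense in $\bP(F) \simeq \bP^{m_0-1}$.

Let $\bar{Q}$ be the restriction to $\bP(F)$ of the analogue of $Q$ for $X_0$. By
(\ref{eqn:small}), the sections of $\bar{Q}$ given by the $\epsilon_j$, $j \notin I_1$, are
zero. Thus, $\bar{Q}$ is a quotient of $\cO^{\oplus m_1}$. Also, $c(\bar{Q}) = (1+h)^c$ by
specialization (see \cite[\S 20.3]{Fulton}). So the kernel of
$\cO^{\oplus m_1} \to \bar{Q}$ has rank $m_1 - c$ and total Chern class $(1+h)^{-c}$, whose
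term of degree $m_0 - 1$ is non-zero. This yields $m_0 - 1 \leq m_1 - c$, and hence $c = 1$.
Then $X$ is a hypersurface with normal bundle $\cO_X(2)$.
\end{proof}

We may now prove our main result:

\begin{theorem}\label{thm:main}
Let $R_0$ be a discrete valuation ring whose fraction field $K_0$ has characteristic $0$.
Let $\cX_0,\cX_1 \subset \bP^N_{R_0}$ be closed subschemes, smooth over $R_0$, whose
geometric fibers are non-degenerate varieties of dimension $n$, where $2N/3 < n < N$. Assume
that these fibers are not quadrics. Then every $g \in \PGL_{N+1}(K_0)$ that sends the generic
fiber of $\cX_0$ to that of $\cX_1$ lies in $\PGL_{N+1}(R_0)$, and sends $\cX_0$ to $\cX_1$.
\end{theorem}

\begin{proof}
Assume that $g \notin \PGL_{N+1}(R_0)$. By the theory of elementary divisors, we may change
coordinates over $R_0$ in the source and the target so that $g$ is as in
\S \ref{subsec:norms}. Propositions \ref{prop:tame} and \ref{prop:complete} (ii) then yield
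$Q \simeq \cO_X(1)^{\oplus c}$. So $X$ is a quadric by Proposition \ref{prop:split}, a
contradiction. The last assertion holds because each $\cX_i$ is the closure of its generic
fiber.
\end{proof}

\subsection{Automorphisms and moduli}
\label{subsec:moduli}

We first apply Theorem \ref{thm:main} to constant families.

\begin{theorem}\label{thm:aut}
Let $X \subset \bP^N_{\bC}$ be a smooth, possibly degenerate variety of dimension
$n > 2N/3$. If $\Aut(X)$ is infinite, in particular if $H^0(X,T_X) \neq 0$, then $X$ is a
linear space, or a quadric hypersurface in its linear span. Thus, $X$ is a complete
intersection.
\end{theorem}

\begin{proof}
We may replace $\bP^N$ with the span of $X$, and assume that $c \geq 1$. Then $\Pic(X)$ is
generated by $\cO_X(1)$. Also, $X$ is linearly normal, as Zak proved this whenever
$n > 2(N-1)/3$ (see \cite[Chap.~II, \S 2]{Zak}). So $\Aut(X)$ is a closed subgroup of
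$\PGL_{N+1}(\bC)$. If it is infinite, then it contains a closed affine curve. A branch at
infinity of this curve yields an element of $\PGL_{N+1}(\bC((t)))$ that stabilizes $X$ and
does not lie in $\PGL_{N+1}(\bC[[t]])$. By Theorem \ref{thm:main}, $X$ is a quadric.
\end{proof}

Next, fix the Hilbert polynomial of a subvariety of $\bP^N$ of dimension $n > 2N/3$ and
degree at least $3$. Let $H$ be the open subscheme of the corresponding Hilbert scheme of
$\bP^N_{\bZ}$ whose geometric points are the smooth non-degenerate varieties. Let
$H' \subset H$ be the schematic closure of $H_{\bQ}$.

\begin{theorem}\label{thm:moduli}
The action of $\PGL_{N+1}$ on $H'$ is proper, with finite stabilizers. Thus, the stack
$[H'/\PGL_{N+1}]$ is separated over $\bZ$, and has a coarse moduli space which is a separated
algebraic space.
\end{theorem}

\begin{proof}
The morphism $\PGL_{N+1} \times H' \to H' \times H'$ is affine, and its source is flat and of
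finite type over $\bZ$. It suffices to check the valuative criterion of properness on discrete
valuation rings whose fraction field is the residue field of a generic point of the source
(see \cite[Tag 0208]{Stacks}). These fields have characteristic $0$, so Theorem
\ref{thm:main} applies. The morphism is therefore proper and affine, that is, finite. The
last assertion follows from the theorem of Keel and Mori (see \cite{KM}).
\end{proof}

In particular, a variety in $H$ over a field of positive characteristic has only finitely
many projective automorphisms, if it lifts to characteristic $0$ as a subvariety of $\bP^N$.

\begin{example}\label{ex:sharp}
The Grassmannian of $2$-planes in $\bC^5$ has dimension $6$ in $\bP^9$, and the spinor
variety of dimension $10$ lies in $\bP^{15}$. Both satisfy $n = 2N/3$, and both are
homogeneous. So none of the three theorems above extends to $n = 2N/3$.
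\end{example}

\section{Some numerical results on varieties covered by lines}
\label{sec:num}

\subsection{Hyperplanes tangent along lines}
\label{subsec:defect}

Throughout this section, we keep the notation of \S\S \ref{subsec:zak} and
\ref{subsec:lines}; in particular, the characteristic is $0$ and $n \geq 2c+1$. We assume
that $X$ is covered by lines and that $b \geq 0$. Recall that the \emph{dual defect} of $X$
is the dimension of the contact locus of a general tangent hyperplane.

The following inequality appears in the work of Ionescu and Russo (see \cite{IR13, IR14}).
We give the argument, since we need the case of equality.

\begin{lemma}\label{lem:defect}
If $b \geq 1$, then $2e \geq n-c+1$. If equality holds, then $X$ has dual defect $c-1$.
\end{lemma}

\begin{proof}
Let $x \in X^0$, and let $J \subset Z_x \times \bP(Q_x^*)$ be the set of pairs $(\ell,\xi)$
such that $\xi \in A_{\ell}$. By Lemma \ref{lem:tame} (i), we have
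$\dim(J) \geq p + b - 1 = n + c - 2e - 2$. A form $\xi$ is tangent along the cone over its
fiber in $J$, so this fiber has dimension at most $c-2$ by Zak's theorem. Thus,
$\dim(J) \leq 2c-3$, which yields the inequality. If equality holds, then a general
$\xi \in Q_x^*$ has a fiber of dimension $c-2$, and hence a contact locus of dimension $c-1$.
\end{proof}

\subsection{Chern classes of the normal bundle}
\label{subsec:chern}

We now prove the statement used in \S \ref{subsec:complete}. In one extremal case, we need
two classification results. First, a smooth variety of dimension $n$ with positive dual defect
is either a scroll, or has dual defect at most $(n+2)/3$, with equality only for the spinor
variety of dimension $10$ (see \cite{IR14}). Second, consider a smooth variety of dimension
$n \geq 3$ with Picard group generated by $\cO(1)$ and canonical bundle $\cO(2-n)$. Its degree
is $2\gamma - 2$, where $h^0(\cO(1)) = n + \gamma - 1$; and if $\gamma = 6$, then $n \leq 6$
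(see \cite{Mukai} or \cite[\S 2]{DK}).

\begin{proposition}\label{prop:chern}
The classes $c_i(Q)$ are scalar for all $i \leq b+2$.
\end{proposition}

\begin{proof}
First assume that $b = 0$. The case where $c = 1$ is clear. If $c = 2$, then
$c_2(Q(1)) = \deg(X) h^2$ by the self-intersection formula. If $c \geq 3$, then
$n - c \geq 4$ and (\ref{eqn:barth}) applies.

Now assume that $b \geq 1$. By (\ref{eqn:barth}), it suffices to show that $2b + 4 \leq n-c$.
Lemma \ref{lem:defect} and the inequality $n \geq 2c+1$ yield
\[ 2b + 3 \leq 3c - n + 2 \leq n - c. \]
So we only have to exclude the case where both are equalities. Then
\[ c = 2b+2, \quad e = b+2, \quad n = 4b+5, \]
and $X$ has dual defect $2b+1$. As $X$ is non-linear with a cyclic Picard group, it is not a
scroll; as $n$ is odd, it is not the spinor variety. Thus, $3(2b+1) < n+2 = 4b+7$, that is,
$b = 1$.

So $X$ has dimension $9$ in $\bP^{13}$, and $\omega_X \simeq \cO_X(-7)$. By Zak's theorem on
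linear normality, $h^0(\cO_X(1)) = 14$. Hence $\gamma = 6$, which contradicts $n = 9$.
\end{proof}

\end{document}
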